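\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ve}{\varepsilon}
\newcommand{\zz}{\langle z\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\re}{Re}

\title[Electrokinetic Instability]{Electrokinetic Instability in the Nernst-Planck-Navier-Stokes and Nernst-Planck-Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Nernst-Planck-Navier-Stokes equations for a binary electrolyte between an ion-selective membrane and a reservoir, in two and three dimensions. We prove that the motionless conducting state is linearly and nonlinearly unstable at all voltages $\frac43\log h+C\le V\le h/C$, where $h\gg1$ is the width of the cell in Debye lengths. We determine the growth rates and construct steady convective states. We also prove linear instability for the Nernst-Planck-Euler equations. The diffusivities, the viscosity and the coupling constant are arbitrary.
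\end{abstract}

\maketitle

\section{Introduction}

We study the passage of an electric current through a liquid containing two ionic species of valences $\pm1$. The concentrations obey the Nernst-Planck equations
\begin{align}
&\partial_tc_1+u\cdot\nabla c_1=D_1\nabla\cdot(\nabla c_1+c_1\nabla\Phi),\label{np1}\\
&\partial_tc_2+u\cdot\nabla c_2=D_2\nabla\cdot(\nabla c_2-c_2\nabla\Phi),\\
&-\ve\Delta\Phi=\rho=c_1-c_2,
\end{align}
and the velocity obeys
\begin{equation}\label{ns}
\partial_tu+u\cdot\nabla u-\nu\Delta u+\nabla\Pi=-K\rho\nabla\Phi,\qquad\nabla\cdot u=0.
\end{equation}
Here $\Phi$ is the potential in units of the thermal voltage, $\Pi$ is the pressure, $D_1,D_2>0$ are the diffusivities, $\ve>0$ is a rescaled permittivity, and $K>0$ is proportional to the temperature. This is the Nernst-Planck-Navier-Stokes (NPNS) system if $\nu>0$, and the Nernst-Planck-Euler (NPE) system if $\nu=0$.

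The liquid fills the layer $\{(x,y):x\in\mathbb R^{d-1},\ 0<y<H\}$, $d=2,3$, and solutions are periodic in $x$. The bottom is a membrane which only cations can cross, and the top is in contact with a neutral reservoir:
\begin{align}
&c_1=\gamma,\quad\partial_yc_2-c_2\partial_y\Phi=0,\quad\Phi=0&&\text{at }y=0,\label{bc0}\\
&c_1=c_2=\bar c,\quad\Phi=V&&\text{at }y=H,\label{bc1}
\end{align}
with positive constants $\gamma,\bar c,V$. On both walls $u=0$ if $\nu>0$, and $u\cdot e_y=0$ if $\nu=0$. A steady solution with $u=0$ which depends only on $y$ is called a \emph{conduction state}.

Global existence is known in many settings. For NPNS we refer to \cite{BFS,CI} in two dimensions, and to \cite{CILfar,Lmix} for two species in three dimensions as long as the velocity stays regular. Ignatova and Shu \cite{IS} proved global existence for NPE on $\mathbb T^2$ and justified the inviscid limit. Their existence result was extended to many species in \cite{ALW} and to bounded domains in \cite{DLMP}.

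For blocking or uniformly selective boundary conditions, which admit steady states without current, the Boltzmann states are globally stable in two dimensions \cite{CI} and locally stable in three \cite{CILnear}. Constantin, Ignatova and Lee \cite{CILst} proved, for Dirichlet conditions, that one-dimensional states with weak currents are globally stable. They also constructed steady flows driven by nonconstant boundary data. Further stability results are in \cite{Lweak,PW}, and a finite dimensional attractor is obtained in \cite{Latt}.

Much of this work is motivated by what happens at strong currents. As $V$ grows, the salt is depleted near the membrane, the current saturates, and an extended layer of space charge forms \cite{RS}. The liquid then starts to move. This \emph{electrokinetic instability} was predicted by Rubinstein and Zaltzman \cite{RZ,RZ2}, who formally replaced the charged layer by a slip condition with coefficient $V^2/8$. The asymptotic theory was refined in \cite{ZR}, where the onset voltage is logarithmic in the Debye length. The instability has been observed in experiments \cite{Rexp} and in simulations \cite{DNS,DAM}, and it is a principal mechanism of overlimiting conductance in electrodialysis. As noted in \cite{Lmix}, the analytical evidence comes from simplified models. We know of no earlier proof for the equations \eqref{np1}--\eqref{ns} themselves.

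In this paper we give such a proof. Let
\begin{equation}
h=H\sqrt{\bar c/\ve},\qquad Z=V-\tfrac43\log h,\qquad\kappa=\ve K,\qquad D=\frac{2D_1D_2}{D_1+D_2}.
\end{equation}
All material parameters and boundary concentrations may be fixed arbitrarily. We require only that the cell is many Debye lengths wide, and that $Z\ge C$ and $V\le h/C$. These voltages lie on the plateau of the current-voltage curve, where the current is close to its limiting value.

In Section~\ref{sec:lin} we prove Theorem~\ref{thm:lin}: the conduction state has a band of growing modes, with rates asymptotic to $\kappa Z^2k^2/(8\nu+8\sqrt{\nu D})$ at wave number $k$. The threshold $\frac43\log h+O(1)$ is sharp for modes of wavelength of order $h^{-2/3}H$. The linearized problem is not self-adjoint, and its coefficients are singular on several scales as $h\to\infty$. We take the perturbation of the total normal stress as an unknown. This turns the ionic equations into scalar equations with maximum principles, which give estimates uniform in $h$. They show that the feedback of the velocity on itself, through the ions, is close to an operator of rank one with a positive eigenvalue. The leading term is the slip of \cite{RZ,RZ2}, so the mechanism is theirs.

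In Section~\ref{sec:nonlin} we prove nonlinear instability, with an unstable manifold whose dimension is at least of order $h^{2(d-1)/3}$ for bounded $Z$ and fixed aspect ratio. We also show that for $Z\ge C\sqrt{\log h}$ there are steady states with $u\not\equiv0$. Thus steady states are not unique, and they need not share the translation invariance of the data. Section~\ref{sec:euler} treats the NPE system. Estimates for the conduction state and for the linearized fluid equation are proved in the appendices. We do not prove stability of long waves below the threshold, and we do not estimate the current carried by developed convection.

\section{Linear instability of the conduction state}\label{sec:lin}

Below, $C$ denotes positive constants which depend only on $D_1,D_2,\nu,\kappa$ and $\gamma/\bar c$. The symbols $O(\cdot)$ and $\asymp$, and the thresholds in all statements, have the same dependence. We set $V_0=1+|\log(\gamma/\bar c)|$. For $V\ge V_0$ there is exactly one conduction state (Proposition~\ref{prop:base}). A \emph{normal mode} with wave number $k=|\xi|$ is a nonzero solution of the equations linearized at this state which depends on $(x,t)$ through the factor $e^{\lambda t+i\xi\cdot x}$.

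\begin{theorem}\label{thm:lin}
Let $\nu>0$. There exist $C_*,\delta_*>0$ such that the following holds for $h\ge C_*$ and $V_0\le V\le\delta_*h$.

\emph{(i)} If $Z\ge C_*$, then for every $k$ in the range
\begin{equation}\label{band}
\max\{C_*Z^{-1},\,h^{2/3}e^{-Z}\}\le kH\le C_*^{-1}h^{2/3}Z^{-5/3}
\end{equation}
there is a normal mode with nonzero velocity and real growth rate $\lambda\asymp Z^2k^2$. The right end of \eqref{band} is at least twice the left end.

\emph{(ii)} If, within this range, $Z\to\infty$, $ZkH\to\infty$ and $Z^{5/3}h^{-2/3}kH\to0$, then
\begin{equation}\label{rate}
\lambda=(1+o(1))\,\frac{\kappa Z^2k^2}{8(\nu+\sqrt{\nu D})}.
\end{equation}

\emph{(iii)} Whatever the sign of $Z$, every normal mode with $\re\lambda\ge0$ satisfies
\begin{equation}\label{upper}
(\re\lambda+k^2)H^2\le Ch^{4/3}(e^{Z}+e^{Z/4}).
\end{equation}
\end{theorem}

For bounded $Z\ge C_*$, part (iii) shows that the largest wave numbers and growth rates in (i) have the optimal order. It also shows that these wave numbers are stable when $Z$ is sufficiently negative.

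We start by rescaling. In the conduction state $j=c_1'+c_1\Phi'$ is a positive constant. Let $\Lambda=(\ve/j)^{1/3}$. We measure lengths in units of $\Lambda$, times in units of $\Lambda^2$, velocities in units of $\Lambda^{-1}$, and concentrations in units of $\ve\Lambda^{-2}$. This gives the same system with $\ve=j=1$, with $\kappa$ in place of $K$, and with $\ell=H/\Lambda$ in place of $H$. The quantities $D_i$, $\nu$, $V$, $kH$ and $\lambda H^2$ do not change. All proofs are written in these units unless stated otherwise.

We denote the concentrations of the conduction state by $p=c_1$ and $n=c_2$, and we put $E=\Phi'$, $\rho=p-n$, $\sigma=p+n$. Then
\begin{equation}\label{base}
p'=1-pE,\qquad n'=nE,\qquad E'=-\rho,\qquad\sigma=z+\tfrac12E^2,\quad\text{where }z=y-y_0.
\end{equation}
The constant of integration $y_0$ is the thickness of the space charge layer. We write $\zz=1+|z|$ and $E_0=\sqrt{2|z|}$. The following is proved in Appendix~\ref{app:base}.

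\begin{proposition}\label{prop:base}
For $V\ge V_0$ the conduction state exists and is unique, and $j>0$, $E>0$, $p\ge n>0$. If $h$ is large and $V/h$ is small, then $\ell\asymp h^{2/3}$ and $p\ge C^{-1}e^{-Z/2}$. If in addition $Z$ is large, then $y_0\asymp Z^{2/3}$, $y_0\le\ell/2$, $E(0)^2\le C\ell$, $E(y_0+1)\ge C^{-1}$, and
\begin{align}
&Z=\tfrac{2\sqrt2}{3}y_0^{3/2}+O(y_0),\label{Zy}\\
&E_0\le E\le E_0+C+2/y,\qquad n\le Ce^{-|z|}&&\text{on }(0,y_0],\label{left}\\
&n\asymp\zz,\qquad E\le C\zz^{-1},\qquad\rho\le C\zz^{-2},\qquad|\rho'|\le C\zz^{-3/2}&&\text{on }[y_0,\ell].\label{right}
\end{align}
\end{proposition}

By rotation invariance it suffices to construct modes for $d=2$. We perturb $(c_1,c_2,\Phi,u\cdot e_y)$ by $(P,Q,\phi,w)(y)e^{\lambda t}\cos kx$, and the horizontal velocity by $-k^{-1}w'e^{\lambda t}\sin kx$. We define $b$ by $Q=n(b+\phi)$ and put $\Delta_k=\partial_y^2-k^2$. The linearized ionic equations are
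\begin{equation}\label{ion}
\begin{aligned}
&\lambda P+p'w=D_1\big[(P'+EP+p\phi')'-k^2(P+p\phi)\big],\\
&\lambda Q+n'w=D_2\big[(nb')'-k^2nb\big],\\
&-\Delta_k\phi=P-Q,\\
&P=\phi=0\ \text{ at }y=0,\ell,\qquad b'(0)=b(\ell)=0.
\end{aligned}
\end{equation}
Up to a gradient, the linearized force has amplitude $\kappa(\rho'\phi+E\Delta_k\phi)e_y$. The curl of \eqref{ns} therefore gives
\begin{equation}\label{fluid}
\cA w:=-\Delta_k(\lambda-\nu\Delta_k)w=\kappa k^2(F'-k^2E\phi),\qquad F=E\phi'+\rho\phi,
\end{equation}
with $w=w'=0$ at $y=0,\ell$.

We use some elementary bounds. For $\mu\ge0$ let $\cG_\mu$ be the Dirichlet Green function of $-\partial_y^2+\mu^2$ on $(0,\ell)$. Let $\psi_\mu(y)=\sinh\mu(\ell-y)/\sinh\mu\ell$, with $\psi_0=1-y/\ell$, and let $R_\mu=(\mu+1/\ell)^{-1}$. The explicit formulas give
\begin{equation}\label{green}
\begin{gathered}
0\le\psi_\mu\le Ce^{-y/R_\mu},\qquad|\psi_\mu'|\le1/R_\mu,\\
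0\le\cG_\mu(y,s)\le C\min(y,s,R_\mu)e^{-|y-s|/R_\mu},\qquad|\partial_y\cG_\mu(y,s)|\le Ce^{-|y-s|/R_\mu}.
\end{gathered}
\end{equation}
For $s<y$ the last bound holds with the extra factor $\min(1,s/R_\mu)$.

The main step is to solve \eqref{ion} for a given $w$. For $\lambda,k\ge0$ we set
\begin{equation}\label{param}
R=(\lambda+\ell^{-2})^{-1/2},\qquad Y=\min(\ell,1/k),\qquad B=1+\log\frac YR,\qquad\eta=\frac1{y_0}+\frac{y_0}R+kR,
\end{equation}
and $\psi=\psi_\mu$ with $\mu^2=k^2+\lambda/D$. If $\eta\le1$, then $R_\mu\asymp R\le Y\asymp R_k$. Let $X$ be the Banach space of continuous functions on $[0,\ell]$ with finite norm
\begin{equation}\label{norm}
\|w\|=R\sup_{y>0}\frac{|w(y)|}{\min(y,1)^2}.
\end{equation}

\begin{theorem}\label{thm:ion}
Assume all the hypotheses of Proposition~\ref{prop:base}. If $\eta$ is small enough and $B\le y_0$, then \eqref{ion} has a unique solution for every continuous $w$. For $w\in X$ and $G=-D^{-1}\int_0^\ell\psi w$, it satisfies
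\begin{align}
&\Big|\int_0^yF-\frac G3\,y(2y_0-y)\Big|\le C\eta^{1/3}y_0^2\|w\|&&\text{on }[0,y_0],\label{F1}\\
&|F|\le C\big(y_0\zz^{-3}+B\zz^{-2}\big)\|w\|&&\text{on }[y_0,\ell],\label{F2}
\end{align}
and
\begin{equation}\label{F3}
\|F\|_{L^1}\le Cy_0^2\|w\|,\qquad\|F\|_{L^\infty(0,1)}\le Cy_0^{3/2}\|w\|,\qquad|E\phi|\le\frac{Cy_0^3}{y+y_0}\|w\|.
\end{equation}
\end{theorem}

\begin{proof}
We prove a priori estimates. For $w=0$ they give uniqueness, and existence then follows from the Fredholm alternative.

\vspace{1ex}\noindent{\bf Reformulation.}
The perturbation of the normal stress $\sigma-\frac12E^2$ is
\[
\Sigma=P+Q-E\phi'.
\]
From \eqref{base} and the Poisson equation we have
\begin{equation}\label{alg}
2P-\Sigma=E\phi'-\Delta_k\phi,\quad 2Q-\Sigma=E\phi'+\Delta_k\phi,\quad 2p'-1=\rho'-\rho E,\quad 2n'-1=-\rho'-\rho E.
\end{equation}
The sum of the two normal fluxes is $P'+EP+p\phi'+nb'=\Sigma'+k^2E\phi$. Dividing the first two equations of \eqref{ion} by $D_1$ and $D_2$ and adding them, we obtain
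\begin{equation}\label{S0}
\Delta_k\Sigma-2k^2\rho\phi=\frac{\lambda P+p'w}{D_1}+\frac{\lambda Q+n'w}{D_2}.
\end{equation}
We write this as
\begin{equation}\label{Seq}
\Sigma''-\mu^2\Sigma=\frac wD+r,\qquad r=2k^2\rho\phi+\frac{\lambda(2P-\Sigma)+(2p'-1)w}{2D_1}+\frac{\lambda(2Q-\Sigma)+(2n'-1)w}{2D_2}.
\end{equation}
Substituting $P=Q-\Delta_k\phi$ and $p'=n'+\rho'$ in \eqref{S0}, we also get
\begin{equation}\label{beq}
(D_1+D_2)\big[(nb')'-k^2nb\big]=\Delta_k(D_1\Sigma+\lambda\phi)-2D_1k^2\rho\phi-\rho'w.
\end{equation}
The second identity in \eqref{alg} has the two equivalent forms
\begin{equation}\label{phieq}
-\phi''-E\phi'+(2n+k^2)\phi=\Sigma-2nb,\qquad(n\phi')'=n(2Q+k^2\phi-\Sigma).
\end{equation}
Applying $\partial_y-E$ to the first form gives
\begin{equation}\label{eeq}
-\phi'''+(\sigma+E^2+k^2)\phi'=\Sigma'-E\Sigma-2nb'+k^2E\phi.
\end{equation}
The boundary conditions imply
\begin{equation}\label{bcs}
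E\phi'+\Sigma=Q=nb\ \text{ at }y=0,\qquad E\phi'+\Sigma=\phi''=0\ \text{ at }y=\ell.
\end{equation}
We shall show that $\cM\le C\|w\|$, where
\[
M=\|w\|+\sup_{[0,\ell]}\frac{|\Sigma|}{\min(y_0+y,R)}+\sup_{[y_0,\ell]}|\Sigma'|,\qquad\cM=M+B^{-1}\|b\|_{L^\infty}+\|nb'\|_{L^\infty}.
\]

\vspace{1ex}\noindent{\bf Bounds on the electric potential.}
Let $0\le\zeta\le1$ be a fixed smooth function of $z$, equal to $1$ for $z\le0$ and to $0$ for $z\ge1$. Put $\bar\phi=C_1+\int_y^\ell\zeta/E$. For a large constant $C_1$,
\[
-\bar\phi''-E\bar\phi'+(2n+k^2)\bar\phi\ge\zeta+\zeta'/E+2C_1n\ge1+n,\qquad-E(0)\bar\phi'(0)=1.
\]
Also $|\Sigma|\le Cy_0\cM(1+n)$, and $|E(0)\phi'(0)|\le Cy_0\cM$ by \eqref{bcs} and $B\le y_0$. We apply the maximum principle to \eqref{phieq}, with a Neumann condition at $0$ and a Dirichlet condition at $\ell$. It gives $|\phi|\le\|b\|_{L^\infty}+Cy_0\cM\bar\phi$. Hence
\begin{equation}\label{phi0}
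|\phi|\le Cy_0\cM\zz^{1/2}\ \text{ on }[0,y_0],\qquad|\phi|\le Cy_0\cM\ \text{ on }[y_0,\ell].
\end{equation}
On $[0,y_0]$ we have $\zz^{1/2}\le CE$, so that
\begin{equation}\label{Qleft}
|Q|\le Cy_0\cM\min(n',e^{-|z|/2})\quad\text{on }[0,y_0].
\end{equation}
Since $E$ is nonincreasing, $\int_0^yn\le n(y)/E(y)$. Integrating the second form of \eqref{phieq}, and using $ky_0\le1$, we find
\begin{equation}\label{phileft}
|E\phi'|+|P|+|Q|\le Cy_0\cM\quad\text{on }[0,y_0].
\end{equation}
Because $\phi(0)=0$ and $\rho=-E'\ge0$, it follows that
\begin{equation}\label{rhophi}
E|\phi|(y)+\int_0^y\rho|\phi|\le\int_0^yE|\phi'|\le Cy_0y\cM\quad\text{for }y\le y_0.
\end{equation}

On $[y_0,\ell]$ we have $y\asymp y_0+\zz$, and the right side of \eqref{eeq} is $O(\cM y/\zz)$. Lemma~\ref{lem:bar} gives the first of the bounds
\begin{equation}\label{phiright}
|\phi'|\le C\cM y\zz^{-2},\qquad|\phi''|\le C\cM y\zz^{-3/2},\qquad|\phi|\le C\cM(B+y_0\zz^{-1})\quad\text{on }[y_0,\ell].
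\end{equation}
Then $|\phi'''|\le C\cM y/\zz$ by \eqref{eeq}, and the second bound follows by interpolation on intervals of length $\zz^{-1/2}$. The third follows from Lemma~\ref{lem:bar} applied to $-\phi''+(2n+k^2)\phi=\Sigma-2nb+E\phi'$. In particular, \eqref{bcs} gives $|\Sigma(\ell)|\le C\cM\ell^{-2}$.

\vspace{1ex}\noindent{\bf Bounds on the electrochemical potential of the anions.}
Let $M'=M+\eta\cM$. By \eqref{Qleft}, $|\lambda Q+n'w|\le CM'n'/R$ on $[0,y_0]$. By \eqref{alg} and \eqref{phiright}, $|\lambda Q+n'w|\le CM'/R$ on $[y_0,R]$. Moreover, $\int_0^yn\le Rn(y)$ for $y\le R$, and $k^2R^2B\le kR\le\eta$. Integrating the second equation of \eqref{ion} from $0$ therefore gives
\begin{equation}\label{bnear}
|b'|\le CM'/R\quad\text{on }[0,R].
\end{equation}

On $[R/2,\ell]$, where $n\asymp y$, we use \eqref{beq} instead. Define
\begin{gather*}
\Theta=D_1(\Sigma-\Sigma(\ell))+\lambda\phi,\qquad\beta=(D_1+D_2)b-\Theta/n,\\
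J=(D_1+D_2)nb'-\Theta'+\int_{R/2}^y\big(2D_1k^2\rho\phi+\rho'w+D_1k^2\Sigma(\ell)\big).
\end{gather*}
The functions $\Theta/R$ and $\Theta'$, and the last integral, are $O(M')$. Consequently
\[
J'=k^2n\beta,\qquad n\beta'=J+O(M'),\qquad J(R/2)=O(M'),\qquad\beta(\ell)=0.
\]
If $k=0$, then $J$ is constant. If $k>0$ and $J$ has its maximum in $(R/2,\ell]$, then $\beta=0$ and $\beta'\le0$ at that point, so $J\le CM'$. The minimum is treated in the same way. Thus $|J|+|n\beta'|+|nb'|\le CM'$.

Let $y\ge Y/2$. We claim that $[y,y+Y]\cap[0,\ell]$ contains a point where $|\beta|\le CM'$. If $y+Y\ge\ell$, we take $\ell$. Otherwise $Y=1/k$, and the claim follows by integrating $J'=k^2n\beta$ over this interval. Since $|\beta'|\le CM'/y$, we get $|\beta|\le CM'$ on $[Y/2,\ell]$ and $|\beta|\le CBM'$ on $[R/2,\ell]$. Together with \eqref{bnear}, this gives $\cM\le CM'$. For small $\eta$ we conclude that
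\begin{equation}\label{MM}
\cM\le CM.
\end{equation}

\vspace{1ex}\noindent{\bf Bounds on the stress.}
On $[0,y_0]$ we have $|p'|\le2-p'$ and $p\le\frac12E^2\le C(y_0+y^{-2})$. Integration by parts gives
\begin{equation}\label{wall}
\int_0^{y_0}\min(y,1)^3(1+|p'|+n')\le Cy_0.
\end{equation}
By \eqref{phileft}, \eqref{rhophi} and \eqref{wall},
\[
\int_0^{y_0}\min(y,1)|r|\le C\big(y_0^2/R^2+y_0/R\big)M.
\]
On $[y_0,\ell]$, the bounds \eqref{right}, \eqref{alg} and \eqref{phiright} give
\[
|r|\le CM\big(R^{-2}y\zz^{-3/2}+R^{-2}k^2y_0+R^{-1}\zz^{-3/2}\big).
\]
Hence $\int_I\min(y,1)|r|\le C\eta M$ for every interval $I\subset[0,\ell]$ of length at most $R$. We insert this and \eqref{green} into the formula
\[
\Sigma(y)=\Sigma(0)\psi(y)+\Sigma(\ell)\psi(\ell-y)-\int_0^\ell\cG_\mu(y,s)\Big(\frac wD+r\Big)(s)\,ds.
\]
The contribution of $r$ is $O(\eta M\min(1+y,R))$, and its derivative is $O(\eta M)$ for $y\ge1$. The contribution of $w$ is $O(\|w\|\min(y,R))$. Its first derivative is $O(\|w\|)$ and equals $G$ at $y=0$, and its second derivative is $O(\|w\|/R)$. With $\Sigma_0(y)=\Sigma(0)+Gy$ we obtain
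\begin{equation}\label{Sest}
M\le C\big(\|w\|+|\Sigma(0)|/y_0+\eta M\big),\qquad|\Sigma-\Sigma_0|\le C\eta y_0M\ \text{ on }[0,y_0].
\end{equation}

\vspace{1ex}\noindent{\bf The space charge layer.}
The value $\Sigma(0)$ is determined by the voltage across $[0,y_0]$. On this interval let $g=E\phi'+\Sigma_0$. By \eqref{phieq} and \eqref{bcs},
\[
(ng/E)'=nf,\qquad f=2Q+k^2\phi-(\Sigma-\Sigma_0)+(\Sigma_0/E)',\qquad g(0)=Q(0).
\]
The function $1/E$ is monotone and bounded, so $\int_0^{y_0}|(\Sigma_0/E)'|\le Cy_0M$. With \eqref{phi0}, \eqref{Qleft} and \eqref{Sest}, this yields $\int_0^{y_0}|f|\le C\eta y_0^2M$. Since
\[
\int_s^{y_0}\frac En=\int_s^{y_0}\frac{n'}{n^2}\le\frac1{n(s)},
\]
Fubini's theorem gives
\begin{equation}\label{gL1}
\int_0^{y_0}|g|\le\frac{|Q(0)|}{E(0)}+\int_0^{y_0}|f|\le C\eta y_0^2M.
\end{equation}
Also $|g|\le Cy_0M$. Splitting the integral at $|z|=\eta y_0$, we get $\int_0^{y_0}|g|/E\le C\eta^{1/2}y_0^{3/2}M$. Next,
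\[
\int_0^{y_0}\frac{g-\Sigma_0}E=\phi(y_0)=O(y_0M),\qquad\int_0^{y_0}\Big|\frac1{E_0}-\frac1E\Big|\le C\log y_0
\]
by \eqref{phi0} and \eqref{left}. Therefore
\begin{equation}\label{S00}
\sqrt{2y_0}\,\Big(\Sigma(0)+\frac23Gy_0\Big)=\int_0^{y_0}\frac{\Sigma_0}{E_0}=O(\eta^{1/3}y_0^{3/2}M).
\end{equation}
As $|G|\le C\|w\|$, the estimates \eqref{MM}, \eqref{Sest} and \eqref{S00} imply $\cM\le C\|w\|$ for small $\eta$.

\vspace{1ex}\noindent{\bf Bounds on the force.}
The bounds \eqref{F2} and \eqref{F3} now follow from \eqref{phileft}, \eqref{rhophi} and \eqref{phiright}. On $(0,1)$ we use $\rho\le\frac12E^2$ and $yE\le Cy_0^{1/2}$. For $y\le y_0$, integration by parts gives
\[
\int_0^yF=2\int_0^yE\phi'-E(y)\phi(y)=\int_0^y\Big(2-\frac{E(y)}{E(s)}\Big)(E\phi')(s)\,ds.
\]
By \eqref{gL1} and \eqref{S00}, $E\phi'$ differs from $G(\frac23y_0-s)$ by $O(\eta^{1/3}y_0^2\|w\|)$ in $L^1(0,y_0)$. The ratio $E(y)/E(s)$ lies in $(0,1]$, and by \eqref{left} it differs from $E_0(y)/E_0(s)$ by at most $C/E_0(s)$ when $s\ge1$. Finally,
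\[
\int_0^y\Big(2-\sqrt{\frac{y_0-y}{y_0-s}}\Big)\Big(\frac23y_0-s\Big)ds=\frac13\,y(2y_0-y).
\]
This proves \eqref{F1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lin}]
Under the hypotheses of Theorem~\ref{thm:ion}, and for $w\in X$, we solve \eqref{ion}. We let $\cT w$ be the solution of $\cA(\cT w)=\kappa k^2(F'-k^2E\phi)$ which vanishes with its derivative at both ends. The operator $\cT$ is compact on $X$ and continuous in $(\lambda,k)$. Its nonzero fixed points give normal modes.

\vspace{1ex}\noindent{\bf Reduction to rank one.}
Let $v$ solve
\begin{equation}\label{slip}
\cA v=0,\qquad v(0)=v(\ell)=v'(\ell)=0,\qquad v'(0)=1.
\end{equation}
Put $\theta=k^2y_0^3R^2$ and $\eta_1=\eta^{1/3}+By_0^{-3}\log R$, and assume $\eta_1\le1$. Fix $y$, and let $\chi$ be given by Lemma~\ref{lem:fluid} with the Dirac mass at $y$ as source. By the symmetry of $\cA$,
\[
\cT w(y)=-\kappa k^2\int_0^\ell(\chi'F+k^2\chi E\phi).
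\]
The lemma gives $\chi'(s)=\nu^{-1}v(y)s+O(s^2)$ and $|\chi'(s)|\le CR\min(s,R)$. From \eqref{F1}--\eqref{F3} we have
\begin{gather*}
\int_0^{y_0}sF=\tfrac19Gy_0^3+O(\eta^{1/3}y_0^3\|w\|),\qquad\int_0^{y_0}s^2|F|\le Cy_0^4\|w\|,\\
\int_{y_0}^\ell\min(s,R)|F|\le C(y_0^2+B\log R)\|w\|.
\end{gather*}
Writing $\chi$ as the Green potential of $-\Delta_k\chi$, we also have
\[
k^2\int_0^\ell|\chi E\phi|\le k^2\|\Delta_k\chi\|_{L^1}\sup_s\int_0^\ell\cG_k(s,\cdot)|E\phi|\le Ck^2R^2Yy_0^3\|w\|\le C\eta Ry_0^3\|w\|.
\]
Altogether,
\begin{equation}\label{Tw}
\Big\|\cT w+\frac{\kappa k^2y_0^3}{9\nu}Gv\Big\|_{L^\infty}\le C\eta_1k^2y_0^3R\|w\|.
\end{equation}
To control the weight in \eqref{norm}, we integrate the equation for $\cT w$ twice on $(0,R)$. The resulting affine function is bounded by testing against smooth bumps at scale $R$. This gives
\[
\|(\cT w)''\|_{L^\infty(0,R)}\le C\big(R^{-2}\|\cT w\|_{L^\infty}+k^2\|F\|_{L^1}+k^4R\|E\phi\|_{L^1(0,R)}\big)\le Ck^2y_0^2\|w\|.
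\]
We use this for $y\le1$, where also $0\le v\le Cy$, and we use \eqref{Tw} for $y\ge1$. The result is
\begin{equation}\label{rank}
\|\cT-\cT_0\|_{X\to X}\le C\eta_1\theta,\qquad\cT_0w=\varphi(w)\bar w,
\end{equation}
where
\[
\varphi(w)=\frac{\kappa\theta}{9\nu D}\int_0^\ell\psi w,\qquad\bar w=R^{-2}\min(y,1)\,v.
\]
Note that $\|\bar w\|\le C$ and $|\varphi(w)|\le C\theta\|w\|$.

\vspace{1ex}\noindent{\bf Growing modes.}
Let $A\ge1$ and $\theta\le A$. If $A\eta_1$ is small, we can define
\begin{equation}\label{tau}
\tau=\varphi\big((I-\cT+\cT_0)^{-1}\bar w\big)=\frac{\kappa\theta}{9\nu D}\Big(R^{-2}\int_0^\ell\psi v+O(A\eta_1)\Big).
\end{equation}
If $\tau=1$, then $(I-\cT+\cT_0)^{-1}\bar w$ is a nonzero fixed point of $\cT$. By Lemma~\ref{lem:fluid}, $\int\psi v\asymp R^2$. We may thus fix $A$ such that $\tau<1$ when $\theta=1/A$ and $\tau>1$ when $\theta=A$, provided $\eta_1$ is small.

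Now let $k$ satisfy \eqref{band}, and let $R$ vary so that $\theta$ runs over $[1/A,A]$. Then $R\asymp(kZ)^{-1}$. Since $\ell\asymp h^{2/3}$, the three inequalities in \eqref{band} give
\[
R\le C\ell/C_*,\qquad\log R\le Z+C,\qquad y_0/R\le C/C_*.
\]
Moreover $kR\asymp1/Z$ and $B\le C\log Z$. For large $C_*$, therefore, $\lambda=R^{-2}-\ell^{-2}\asymp Z^2k^2$, $B\le y_0$, and $\eta_1$ is as small as we wish. The intermediate value theorem gives a $\lambda$ with $\tau=1$. The claim on the ends of \eqref{band} holds if $C_*$ is large and then $\delta_*$ is small. This proves (i).

In the limit of (ii) we have $\eta_1\to0$, $\ell/R\to\infty$ and $\lambda R^2\to1$. Then $\psi(Rs)\to e^{-s/\sqrt D}$. By the bounds of Lemma~\ref{lem:fluid}, $v(Rs)/R$ converges locally to the unique bounded solution of $\nu f''''=f''$ with $f(0)=0$ and $f'(0)=1$. This solution is $\sqrt\nu(1-e^{-s/\sqrt\nu})$. By dominated convergence,
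\[
R^{-2}\int_0^\ell\psi v\to\frac{D\sqrt\nu}{\sqrt D+\sqrt\nu}.
\]
So $\tau=1$ forces $\theta\to9(\nu+\sqrt{\nu D})/\kappa$. Since $y_0^3/Z^2\to9/8$ by \eqref{Zy}, we obtain \eqref{rate}.

\vspace{1ex}\noindent{\bf Upper bounds on the spectrum.}
For (iii), let $(P,Q,\phi,u)$ denote a normal mode, including its dependence on $x$. Put $a=P/p+\phi$ and $b=Q/n-\phi$. The linearized fluxes are $p\nabla a+(P/p)e_y$ and $n\nabla b$. Up to a gradient, the force is $-\kappa$ times their sum. We test the three evolution equations with $\bar a$, $\bar b$ and $\bar u/\kappa$ over a period cell. The terms containing $p'$ and $n'$ cancel in the real part, and
\[
\re\lambda\,\Big(\mathcal E+\frac1\kappa\int|u|^2\Big)+\int\Big(D_1p|\nabla a|^2+D_2n|\nabla b|^2+\frac\nu\kappa|\nabla u|^2\Big)=-\re\int\frac Pp\,(D_1\nabla\bar a+\bar u)\cdot e_y,
\]
where
\[
\mathcal E=\int(P\bar a+Q\bar b)=\int\Big(\frac{|P|^2}p+\frac{|Q|^2}n+|\nabla\phi|^2\Big)\le\int(p|a|^2+n|b|^2).
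\]
The last inequality follows from the Cauchy-Schwarz inequality. With $p_0=\min p$, the right side of the energy identity is at most
\[
\frac{D_1}2\int p|\nabla a|^2+C(p_0^{-2}+p_0^{-1/2})\Big(\mathcal E+\int|u|^2\Big).
\]
The dissipation is at least $C^{-1}k^2(\mathcal E+\int|u|^2)$. Hence $\re\lambda+k^2\le C(p_0^{-2}+p_0^{-1/2})$ if $\re\lambda\ge0$, and \eqref{upper} follows from Proposition~\ref{prop:base}.
\end{proof}

\section{Nonlinear instability and steady convection}\label{sec:nonlin}

We first fix a period $L$ in each horizontal variable. Let $N_L$ be the number of vectors in $\frac{2\pi}L\mathbb Z^{d-1}$ whose length lies in the range \eqref{band}. Then
\[
N_L\ge C^{-1}\big(h^{2/3}Z^{-5/3}L/H\big)^{d-1}
\]
whenever the quantity in parentheses is large.

\begin{theorem}\label{thm:nonlin}
Assume the hypotheses of Theorem~\ref{thm:lin}(i), and let $N_L\ge1$. There is a manifold of dimension $N_L$ through the conduction state with the following property. Each of its points is the value at $t=0$ of a smooth solution of \eqref{np1}--\eqref{bc1} on $(-\infty,0]$, with positive concentrations, which tends exponentially to the conduction state in every $W^{s,2}$ as $t\to-\infty$.

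In particular, there is $\epsilon_0>0$, depending on all the data, such that every $W^{s,2}$ neighborhood of the conduction state contains initial data whose solution reaches $\|u\|_{L^2}\ge\epsilon_0$.
\end{theorem}

\begin{proof}
Let $\cV$ be the space of periodic perturbations $U=(P,Q,u)\in W^{1,2}$ with $\nabla\cdot u=0$, with $P=0$ and $u=0$ on both walls, and with $Q=0$ on the top wall. The blocking condition is natural in the weak formulation, which reads
\[
\partial_tU=\cL U+\mathcal B(U,U)\quad\text{in }\cV'.
\]
Here $-\cL$ is given by a bounded form on $\cV$ which satisfies G\aa rding's inequality. So the spectrum is discrete, and the resolvent is uniformly bounded from $\cV'$ to $\cV$ on each vertical line that misses the spectrum. The quadratic fluxes are $P\nabla\phi$, $Q\nabla\phi$, $Pu$, $Qu$ and $u\otimes u$. Hence $\mathcal B$ is bounded from $L^4\times L^4$ to $\cV'$.

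Theorem~\ref{thm:lin} gives $N_L$ real eigenfunctions $U_i$, with eigenvalues $\lambda_i>0$ and linearly independent velocities. Choose $0<\lambda_0<\min\lambda_i$ so that the line $\re\lambda=\lambda_0$ misses the spectrum. Let
\[
\mathcal X=e^{\lambda_0t}W^{1,2}((-\infty,1);\cV),\qquad\mathcal Y=e^{\lambda_0t}W^{1,2}((-\infty,1);\cV').
\]
Extension to $t\in\mathbb R$ and Plancherel's theorem give a bounded right inverse $\mathcal R\colon\mathcal Y\to\mathcal X$ of $\partial_t-\cL$. Also, $\mathcal B$ is bounded from $\mathcal X\times\mathcal X$ to $\mathcal Y$. By the implicit function theorem, the equation
\[
U=\sum_ia_ie^{\lambda_it}U_i+\mathcal R\mathcal B(U,U)
\]
has, for small $a\in\mathbb R^{N_L}$, a solution $U=\sum a_ie^{\lambda_it}U_i+O(|a|^2)$ in $\mathcal X$ which depends smoothly on $a$. The map $a\mapsto U(0)$ is an embedding near $0$.

The norm of $\cV$ is subcritical for $d\le3$, so parabolic regularity gives $\|U(t)\|_{W^{s,2}}\le C_s|a|e^{\lambda_0t}$ for $t\le0$, with $C_s$ depending on the data. The concentrations are therefore positive for small $a$. For the last assertion we fix a small $a\ne0$, take $\epsilon_0=\|u(0)\|_{L^2}$, and start this solution at a large negative time.
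\end{proof}

\begin{theorem}\label{thm:steady}
Let $\nu>0$. There exist $C_*,\delta_*>0$ such that, if $h\ge C_*$ and
\[
\tfrac43\log h+C_*\sqrt{\log h}\le V\le\delta_*h,
\]
then \eqref{np1}--\eqref{bc1} has a sequence of smooth, horizontally periodic, steady solutions with positive concentrations and $u\not\equiv0$. Their periods converge to a finite positive limit, and they converge to the conduction state.
\end{theorem}

\begin{proof}
We take $d=2$ and look for solutions of period $2\pi/k$ for which the horizontal velocity is odd in $x$ and the other unknowns are even. We multiply $x$ and the horizontal velocity by $k$, so that the function space does not depend on $k$. Inverting the Laplace and Stokes operators, we write the steady problem as
\[
U=\cK_kU+\mathcal Q_k(U),
\]
with $\cK_k$ linear and $\mathcal Q_k$ quadratic. Both are compact and continuous in $k$.

\vspace{1ex}\noindent{\bf The index of one harmonic.}
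The operator $\cK_k$ is the direct sum, over the harmonics $m\ge0$, of operators $\cK(mk)$ acting on functions of $y$. The harmonic $m=0$ has no velocity, and $I-\cK(0)$ is invertible by Theorem~\ref{thm:ion} with $\lambda=k=0$.

For $k>0$ the operator $\cK(k)$, acting on $(P,Q,w)$, is analytic in $k$. In the norm given by the Dirichlet integrals of the concentrations and the velocity, its norm is $O(1/k)$ as $k\to\infty$ with the data fixed. Indeed, the lower order terms of $\cL$ are bounded from $L^2$ to $\cV'$. By the analytic Fredholm theorem, $I-\cK(k)$ is invertible outside a discrete subset of $(0,\infty)$. Its Leray-Schauder index $i(k)=\pm1$ is locally constant there, and equals $1$ for large $k$.

We show that $i$ also takes the value $-1$. Set $\lambda=0$, so that $R=\ell$, and let $k$ vary so that $\theta=k^2y_0^3\ell^2$ runs over $[1/A,A]$. Then $k\ell\asymp1/Z$ and $B=1$, and $\eta_1\le\eta^{1/3}+CZ^{-2}\log h$ is small by our hypotheses. By Theorem~\ref{thm:ion}, the ionic block of $I-\cK(k)$ is invertible on this whole interval, so its index is constant. Its Schur complement is
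\[
I-\cT=(I-\cT+\cT_0)\big(I-(I-\cT+\cT_0)^{-1}\cT_0\big).
\]
The index of $I-\cT$ may be computed in $X$, because the generalized eigenfunctions of $\cT$ for nonzero eigenvalues are smooth. By \eqref{rank} it equals the sign of $1-\tau$. Thus $i$ takes opposite values at the two ends of the interval.

\vspace{1ex}\noindent{\bf Bifurcation.}
Let $k_*=\sup\{k:i(k)=-1\}$. As $k$ crosses $k_*$, the index $i(k)$ changes sign, while $i(mk)=1$ on both sides for all $m\ge2$. So the index of $I-\cK_k$ changes sign. By the homotopy invariance of the degree, as in \cite{Rab}, there are nonzero solutions $U_q\to0$ with wave numbers $k_q\to k_*$. By elliptic regularity they converge smoothly. For large $q$ the concentrations are positive and $\partial_y\Phi>0$ up to the boundary.

Suppose that one of these solutions has $u\equiv0$. Then $\Delta\Phi\nabla\Phi$ is a gradient. The function $g=\partial_x\Phi/\partial_y\Phi$ vanishes on the walls and satisfies
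\[
\nabla\cdot\big((\partial_y\Phi)^2\nabla g\big)=\partial_y\Phi\,\partial_x\Delta\Phi-\partial_x\Phi\,\partial_y\Delta\Phi=0.
\]
Hence $g=0$, and $\Phi$ depends only on $y$. The same is true of $c_1e^\Phi$ and $c_2e^{-\Phi}$, which solve linear elliptic problems with unique solutions. By Proposition~\ref{prop:base}, $U_q=0$, which is a contradiction.
\end{proof}

\section{Linear instability without viscosity}\label{sec:euler}

\begin{theorem}\label{thm:euler}
Let $\nu=0$. There exist $C_*,\delta_*>0$ such that, if $h\ge C_*$, $Z\ge(\log\log h)^2$ and $V\le\delta_*h$, then for all $k$ in some nonempty open interval there is a normal mode with nonzero velocity and real growth rate
\[
\lambda\asymp H^{-2}h^{4/3}(Z^{2/3}+\log h)^{-2}.
\]
\end{theorem}

\begin{proof}
Now $w$ vanishes only to first order at the wall. We replace $\min(y,1)^2$ by $\min(y,1)$ in \eqref{norm}, and we add $R^{-1}\log\ell$ to $\eta$. The exponent $2$ entered the proof of Theorem~\ref{thm:ion} only through \eqref{wall}. Since $p\le C\min(\ell,y_0+y^{-2})$ on $[0,y_0]$, the integral in \eqref{wall} with the weight $\min(y,1)^2$ is at most $C(y_0+\log\ell)$. So Theorem~\ref{thm:ion} remains true.

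Let $R\le\ell/2$, so that $\lambda\asymp R^{-2}$. By \eqref{fluid}, the operator $\cT$ is now
\[
\cT w(y)=-\frac{\kappa k^2}\lambda\int_0^\ell\big(\partial_s\cG_k(y,s)F(s)+k^2\cG_k(y,s)(E\phi)(s)\big)\,ds.
\]
We have $\partial_s\cG_k=\psi_k(y)\cosh ks$ for $s<y$, and $\partial_s\cG_k=O(y/Y)$ for $s>y$. Put $\underline y=\min(y,y_0)$ and
\[
\cT_0w=\frac{\kappa k^2}{3D\lambda}\Big(\int_0^\ell\psi w\Big)\,\underline y(2y_0-\underline y)\,\psi_k.
\]
The bounds \eqref{green} and \eqref{F1}--\eqref{F3} give
\[
\|\cT w-\cT_0w\|_{L^\infty}\le C\eta^{1/3}k^2R^2y_0^2\|w\|,
\]
and, for $y\le1$,
\[
|\cT w(y)|+|\cT_0w(y)|\le Ck^2R^2y\big(y_0^{3/2}+y_0^2/Y+k^2Yy_0^2\big)\|w\|\le Ck^2R^2y_0^{3/2}y\|w\|.
\]
With $\theta=k^2y_0^2R^3$, it follows that $\|\cT-\cT_0\|_{X\to X}\le C\eta^{1/3}\theta$. The operator $\cT_0$ has rank one and norm $O(\theta)$, and its nonzero eigenvalue is $\asymp\theta$. As in \eqref{tau}, there is a constant $A$ such that $\cT$ has a nonzero fixed point for some $R$ with $1/A\le\theta\le A$. This requires that $\eta$ be small, $B\le y_0$ and $R\le\ell/2$ throughout this range.

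To meet these conditions, let $R_0=A_0(y_0+\log\ell)$ and take any $k$ with $1<k^2y_0^2R_0^3<2$. In the above range $R\asymp R_0$ and $kR\asymp y_0^{-1}R_0^{-1/2}$. Hence $\eta\le C/A_0+C/y_0$ and $B\le C\log R_0$. We fix $A_0$ large. Since $y_0\ge C^{-1}(\log\log h)^{4/3}$ and $y_0/\ell\le C\delta_*^{2/3}$, all the conditions hold for large $C_*$ and small $\delta_*$. Finally, $\lambda\asymp R_0^{-2}$ is the stated rate in the original units.
\end{proof}

\appendix

\section{Existence, uniqueness and estimates of the conduction state}\label{app:base}

The first integral in \eqref{base}, which leads to the second Painlev\'e equation for $E$, is classical \cite{Bass}. We need only comparison arguments.

\begin{lemma}\label{lem:bar}
Let $-g''+\alpha g=f$ on $[y_0,\ell]$, with $\alpha\ge C^{-1}\zz$ and with $g(\ell)=0$ or $g'(\ell)=0$. Suppose that $|f|\le\sum_{m=0}^2A_m\zz^{1-m}$ and $|g(y_0)|\le\sum A_m$, where $A_m\ge0$. Then $|g|\le C\sum A_m\zz^{-m}$.
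\end{lemma}

\begin{proof}
Let $g_m=(z+z_0)^{-m}+(2\ell-2y_0-z+z_0)^{-m}$, with $z_0$ a large constant. Then $g_m\asymp\zz^{-m}$, $g_m'(\ell)=0$ and $g_m''\le\frac12\alpha g_m$. So $C\sum A_mg_m$ is a barrier for $\pm g$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:base}]
We use the original units in the first three steps.

\vspace{1ex}\noindent{\bf Existence and signs.}
The anion flux is constant and vanishes at $0$, so $n=\bar ce^{\Phi-V}$. The function $q=pe^\Phi$ solves $(e^{-\Phi}q')'=0$, with $q(0)=\gamma<q(H)=\bar ce^V$. Thus $j>0$ and $p>0$. Given a continuous $q$ with values in $[\gamma,\bar ce^V]$, the monotone problem
\[
-\ve\Phi''=qe^{-\Phi}-\bar ce^{\Phi-V},\qquad\Phi(0)=0,\quad\Phi(H)=V,
\]
has a unique solution, and $0\le\Phi\le V$. Solving for a new $q$ and applying Schauder's theorem gives a conduction state.

For any conduction state, $\rho(0)>0=\rho(H)$ and
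\begin{equation}\label{Erho}
-\ve E''+\sigma E=j,\qquad-\rho''+(\sigma/\ve+E^2)\rho=jE.
\end{equation}
Since $E'(0)<0=E'(H)$, we have $E''\ge0$ at a minimum of $E$. Hence $E>0$, and then $\rho\ge0$ by the maximum principle.

\vspace{1ex}\noindent{\bf Uniqueness.}
We regard $T=\frac\ve2E^2$ as a function of $\Phi\in[0,V]$. Then $\dot T=n-p$ is prescribed at both ends, and
\[
\ddot T+\dot T+j\sqrt{\ve/(2T)}=2\bar ce^{\Phi-V}.
\]
For two states with $j_1\ge j_2$, this equation shows that $T_1-T_2$ has no negative minimum. So $E_1\ge E_2$ as functions of $\Phi$. Both satisfy $\int_0^Vd\Phi/E=H$, so they coincide.

\vspace{1ex}\noindent{\bf The current.}
We have $0<(pn)'=jn\le j\bar c$. This gives $jH\ge\bar c/2$ and $p^2\ge pn\ge\gamma\bar ce^{-V}$. Write $\sigma-\frac\ve2E^2=j(y-Y_0)$. Then
\[
j(H-Y_0)=2\bar c-\tfrac\ve2E(H)^2,\qquad\ve E(H)^2\le\ve(V/H)^2=\bar c\,(V/h)^2,
\]
so $Y_0<H$. If $Y_0>0$, then $\sigma>0$ implies $V\ge\frac23(2j/\ve)^{1/2}Y_0^{3/2}$. Thus $Y_0\le C(V/h)^{2/3}H\le H/2$, and $jH\le4\bar c$.

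In the rescaled units, to which we now return, these bounds give
\[
y_0\le\ell/2,\qquad\ell\asymp n(\ell)\asymp\sigma(0)\asymp h^{2/3},\qquad p\ge C^{-1}e^{-Z/2}.
\]
Also $E(0)^2=2\sigma(0)+2y_0\le C\ell$.

\vspace{1ex}\noindent{\bf The space charge layer.}
Let $y_*=\max(1,y_0)$. For $|y-y_*|<1$ we have $E''\ge\frac12E^3-E-1$. Comparison with $5/(1-(y-y_*)^2)$ gives $E(y_*)\le5$, so $E\le5$ on $[y_*,\ell]$. Integrating $2n=\sigma-\rho\ge z+E'$ over $[y_*,y_*+6]$ gives $n(y_*+6)\ge1$. Since $n'=nE$, we get $n(y_*)\ge C^{-1}$.

On $[0,y_*]$ we have $2n\le\sigma(y_*)\le y_*-y_0+13$, and therefore
\begin{equation}\label{ric}
E'=2n-z-\tfrac12E^2\le y_*-y+13-\tfrac12E^2.
\end{equation}
By comparison, for $0\le y_1\le y\le y_*$,
\begin{equation}\label{Eup}
E(y)\le\sqrt{2(y_*-y_1+13)}+\frac2{y-y_1+2/E(y_1)}.
\end{equation}
We take $y_1=\max(0,y-1)$ and integrate. Since
\begin{equation}\label{volt}
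V=\log\frac{n(\ell)}{n(y_*)}+\int_0^{y_*}E
\end{equation}
and $2\log\ell=\frac43\log h+O(1)$, we find $Z\le\frac{2\sqrt2}3y_*^{3/2}+Cy_*$. So for large $Z$, $y_0=y_*$ is large and $n(y_0)\asymp1$.

The upper bound on $E$ in \eqref{left} now follows from \eqref{Eup}, and the lower bound from $\sigma>0$. The bound on $n$ follows from $n'=nE\ge nE_0$. On $[0,1]$, the identity in \eqref{ric} gives $E'\ge-\frac12E^2$. As $E(0)^2\ge C^{-1}\ell$, this yields $\int_0^1E\ge\log\ell-C$. Then \eqref{volt} and $E\ge E_0$ give the lower bound in \eqref{Zy}.

\vspace{1ex}\noindent{\bf The neutral region.}
On $[y_0,\ell]$ we have $\sigma\ge\max(z,2n(y_0))\ge C^{-1}\zz$. Lemma~\ref{lem:bar} and \eqref{Erho} give first $E\le C\zz^{-1}$, and then $\rho\le C\zz^{-2}$. Hence $|\rho''|\le C\zz^{-1}$, and $|\rho'|\le C\zz^{-3/2}$ by interpolation. Next, $2n=z+O(1)$ and $n\ge C^{-1}$, so $n\asymp\zz$. In particular $n$ doubles within a bounded distance of $y_0+1$. Since $n'=nE$ and $E$ is nonincreasing, $E(y_0+1)\ge C^{-1}$.
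\end{proof}

\section{Estimates for the linearized fluid equation}

\begin{lemma}\label{lem:fluid}
Let $\nu>0$, $\lambda\ge0$ and $kR\le1$. Let $f$ be a measure on $(0,\ell)$ of total variation at most $1$, and let $\cA\chi=f$ with $\chi=\chi'=0$ at both ends. Then
\[
\|\Delta_k\chi\|_{L^1}\le CR^2,\qquad\|\chi^{(m)}\|_{L^\infty}\le CR^{3-m}\quad(m=1,2,3),\qquad\nu\chi''(0)=\int vf,
\]
where $v$ solves \eqref{slip}. Moreover $0\le v\le C\min(y,R)$, $|v''|\le C/R$, and $\int_0^\ell\psi v\asymp R^2$.
\end{lemma}

\begin{proof}
Let $\mu_1^2=k^2+\lambda/\nu$, so that $R_{\mu_1}\asymp R$. Put $e_\mu^\pm(y)=\psi_\mu(y)\pm\psi_\mu(\ell-y)$. The function $\omega=-\Delta_k\chi$ has the form
\[
\omega=\omega_0+a_+e_{\mu_1}^++a_-e_{\mu_1}^-,\qquad\omega_0=\nu^{-1}\int\cG_{\mu_1}(\cdot,s)f(ds).
\]
We have $\chi=\int\cG_k(\cdot,s)\omega(s)\,ds$, and the conditions on $\chi'$ read $\int\omega e_k^\pm=0$. By parity about $\ell/2$, these two equations decouple. The products $e_{\mu_1}^\pm e_k^\pm$ are nonnegative, and they exceed $\frac14$ on $[0,R/C]$. Thus $\int e_{\mu_1}^\pm e_k^\pm\ge R/C$. By \eqref{green}, $\|\omega_0\|_{L^1}\le CR^2$, so $|a_\pm|\le CR$. Therefore
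\[
\|\omega\|_{L^1}\le CR^2,\qquad\|\omega\|_{L^\infty}\le CR,\qquad\|\omega'\|_{L^\infty}\le C.
\]
The bounds on $\chi$ follow from $|\chi'|\le C\|\omega\|_{L^1}$, $k^2|\chi|\le\|\omega\|_{L^\infty}$ and $\chi''=k^2\chi-\omega$. Integration by parts gives $\nu\chi''(0)=\int vf$, and hence $|v|\le CR$.

The same computation applies to $v$, with $\omega_0=0$ and $\int\omega e_k^\pm=1$. It gives $|a_\pm|\le C/R$, $|v'|\le C$ and $|v''|\le C/R$. In particular $v\ge y/2$ on $[0,R/C]$.

Finally, $\cA$ is a product of four first order operators with real constant coefficients. By Rolle's theorem, $v$ has at most three zeros counted with multiplicity. All three are at the ends, so $v>0$ in $(0,\ell)$. With \eqref{green}, this gives $\int\psi v\asymp R^2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALW} E. Abdo, F.-N. Lee, W. Wang, \emph{On the global well-posedness and Gevrey regularity of some electrodiffusion models}, arXiv:2211.07686.

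\bibitem{Bass} L. Bass, \emph{Electrical structures of interfaces in steady electrolysis}, Trans. Faraday Soc. 60 (1964).

\bibitem{BFS} D. Bothe, A. Fischer, J. Saal, \emph{Global well-posedness and stability of electrokinetic flows}, SIAM J. Math. Anal. 46 (2014).

\bibitem{CI} P. Constantin, M. Ignatova, \emph{On the Nernst-Planck-Navier-Stokes system}, Arch. Ration. Mech. Anal. 232 (2019).

\bibitem{CILnear} P. Constantin, M. Ignatova, F.-N. Lee, \emph{Nernst-Planck-Navier-Stokes systems near equilibrium}, arXiv:2008.10440.

\bibitem{CILfar} P. Constantin, M. Ignatova, F.-N. Lee, \emph{Nernst-Planck-Navier-Stokes systems far from equilibrium}, Arch. Ration. Mech. Anal. 240 (2021), 1147--1168.

\bibitem{CILst} P. Constantin, M. Ignatova, F.-N. Lee, \emph{Existence and stability of nonequilibrium steady states of Nernst-Planck-Navier-Stokes systems}, arXiv:2205.11553.

\bibitem{DNS} E. A. Demekhin, N. V. Nikitin, V. S. Shelistov, \emph{Direct numerical simulation of electrokinetic instability and transition to chaotic motion}, arXiv:1306.4259.

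\bibitem{DAM} C. L. Druzgalski, M. B. Andersen, A. Mani, \emph{Direct numerical simulation of electroconvective instability and hydrodynamic chaos near an ion-selective surface}, Phys. Fluids 25 (2013), 110804.

\bibitem{DLMP} D. Du, J. Li, Y. Ma, R. Pang, \emph{Global solutions to the Nernst-Planck-Euler system on bounded domain}, arXiv:2212.12761.

\bibitem{IS} M. Ignatova, J. Shu, \emph{Global solutions of the Nernst-Planck-Euler equations}, arXiv:2101.03199.

\bibitem{Lmix} F.-N. Lee, \emph{Global regularity for Nernst-Planck-Navier-Stokes systems with mixed boundary conditions}, arXiv:2106.01569.

\bibitem{Latt} F.-N. Lee, \emph{Long time dynamics of nonequilibrium electroconvection}, Trans. Amer. Math. Soc. 377 (2024).

\bibitem{Lweak} F.-N. Lee, \emph{Stability of weak electrokinetic flow}, arXiv:2501.04152.

\bibitem{PW} J. Pan, L. Wang, \emph{Stability of electrokinetic Couette states in the Poisson--Nernst--Planck--Navier--Stokes system}, arXiv:2609.29339.

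\bibitem{Rab} P. H. Rabinowitz, \emph{Some global results for nonlinear eigenvalue problems}, J. Funct. Anal. 7 (1971), 487--513.

\bibitem{RS} I. Rubinstein, L. Shtilman, \emph{Voltage against current curves of cation exchange membranes}, J. Chem. Soc. Faraday Trans. 2, 75 (1979).

\bibitem{RZ} I. Rubinstein, B. Zaltzman, \emph{Electro-osmotically induced convection at a permselective membrane}, Phys. Rev. E 62 (2000), 2238.

\bibitem{RZ2} I. Rubinstein, B. Zaltzman, \emph{Electro-osmotic slip of the second kind and instability in concentration polarization at electrodialysis membranes}, Math. Models Methods Appl. Sci. 11 (2001).

\bibitem{Rexp} S. M. Rubinstein et al., \emph{Direct observation of a nonequilibrium electro-osmotic instability}, Phys. Rev. Lett. 101 (2008), 236101.

\bibitem{ZR} B. Zaltzman, I. Rubinstein, \emph{Electro-osmotic slip and electroconvective instability}, J. Fluid Mech. 579 (2007), 173--226.

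\end{thebibliography}

\end{document}
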